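\documentclass{amsart}
\usepackage{amsmath,amssymb,fullpage}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\St}{\mathcal S}
\newcommand{\I}{\mathcal I}
\newcommand{\m}{\mathfrak m}
\newcommand{\kk}{\mathsf k}
\newcommand{\ii}{\mathbf i}
\newcommand{\ve}{\varepsilon}
\newcommand{\sx}{\sigma^{\mathsf x}}
\newcommand{\sz}{\sigma^{\mathsf z}}
\DeclareMathOperator{\Beta}{Beta}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Hidden integrability of the Ising model with Beta distributed couplings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We introduce an exactly solvable two-dimensional Ising ferromagnet with independent random couplings. For each coupling $J$ the variable $\tanh^2 2J$ is Beta distributed. As in the inhomogeneous Beta polymer, the parameters are attached to lines running in two, three or more directions. We compute the quenched free energy on a cylinder of any circumference, and in closed form on the square, triangular and hexagonal lattices. For i.i.d.\ couplings on the square lattice with $\tanh^2 2J\sim\Beta(\frac14,\frac14)$, it equals $\frac12+\frac12\ln2+\frac\pi4$.
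\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Few two-dimensional models with independent quenched disorder can be solved exactly, and most of them are directed polymers, such as the log-Gamma polymer \cite{Sep12} and the Beta polymer \cite{BC17}. Korotkikh \cite{Kor21} discovered that the Beta polymer remains solvable when the weight at $(i,j)$ has law $\Beta(\sigma_i-\rho_j,\rho_j-\omega_{j-i})$. In that model three families of lines carry parameters, and the law of a weight depends on differences of these parameters. He found the third family surprising, and noted that it had no counterpart among solvable vertex models. More recently, Duits and Van Peski \cite{DVP25} found a solvable multi-parameter family of independent Gamma weights for dimers on the Aztec diamond.

Lines in several directions also carry the parameters of Baxter's $Z$-invariant Ising model \cite{Bax78}, where they determine the couplings. This suggests looking for an Ising model in which the lines determine the \emph{laws} of independent couplings. We show that such a model exists, and we compute its quenched free energy.

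The free energy of the pure Ising model has been known since Onsager \cite{Ons44}. With random couplings, exact results are available for layered disorder \cite{MW68}, for the internal energy of spin glasses on the Nishimori line \cite{Nis81}, and for couplings in $\{0,\infty\}$, where the problem reduces to counting percolation clusters \cite{TL71}. Self-dual laws were considered by Fisch \cite{Fis78}. Weak disorder has been studied by field theory \cite{DD83}, and the preprint \cite{OAI26} proves convergence of interfaces to SLE for sufficiently weak two-valued disorder. To our knowledge, no exact formula for the quenched free energy was known for any non-degenerate i.i.d.\ law of finite couplings on the square lattice.

\subsection{Main results: integral expression for the free energy on a cylinder}
For a finite graph with couplings $J_e>0$, the partition function is
\[
Z=\sum_{\sigma\in\{\pm1\}^{\text{vertices}}}\exp\Big(\sum_{e=\{a,b\}}J_e\sigma_a\sigma_b\Big).
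\]
For $\alpha\in(0,1)$ let $P_\alpha$ be the probability law on $(0,\infty)$ with density proportional to $(\sinh 2J)^{\alpha-1}$. Equivalently, $\tanh^22J\sim\Beta(\frac\alpha2,\frac{1-\alpha}2)$. With $\Psi$ the digamma function, set
\[
\ell(\alpha):=\E_{P_\alpha}[\ln\sinh2J]=\tfrac12\Psi\big(\tfrac\alpha2\big)-\tfrac12\Psi\big(\tfrac{1-\alpha}2\big).
\]
Give the square lattice independent couplings, with law $P_\alpha$ on horizontal edges and $P_{1-\alpha}$ on vertical edges. For $\alpha=\frac12$ the couplings are i.i.d. Let $Z_{N,T}$ be the partition function of a cylinder of circumference $N$ and height $T$.

\begin{theo}\label{thmCyl}
For $N\geq2$ and $\alpha\in(0,1)$, almost surely
\[
f_N(\alpha):=\lim_{T\to\infty}\frac{\ln Z_{N,T}}{NT}=\frac{\ln2-\ell(\alpha)}2+\frac1{N^2}\frac{d}{d\alpha}\ln\I_N(\alpha),
\]
where
\[
\I_N(\alpha)=\int_{\R^N}\prod_{i<j}(y_i-y_j)\sinh\big(2\pi(y_i-y_j)\big)\prod_{j=1}^N\Big|\Gamma\big(\tfrac{1+\alpha}4+\ii y_j\big)\Gamma\big(\tfrac{1-\alpha}4+\ii y_j\big)\Big|^{2N}dy_j .
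\]
\end{theo}

The proof constructs an explicit stationary measure for the random transfer matrices. A state of this Markov chain is a closed chain of $2N$ symmetric matrices, in which neighbors differ by a matrix of rank one. The stationary density is a product of powers of their determinants. We compute its total mass by harmonic analysis on positive definite matrices, and the free energy is a logarithmic derivative of that mass.

\subsection{Main results: free energy in the plane}
The quenched free energy per site is the limit of $\E\ln Z$ divided by the number of sites, along large boxes. Define
\begin{equation}\label{F}
F(\alpha)=\frac14+\frac\alpha2\big(\ln2+\ell(\alpha)\big)+\frac\pi8\tan\frac{\pi\alpha}2+\frac{\pi\alpha}4\cot\pi\alpha .
\end{equation}

\begin{theo}\label{thmPlane}
Let the couplings be independent. Let $\alpha,\alpha_1,\alpha_2,\alpha_3\in(0,1)$ with $\alpha_1+\alpha_2+\alpha_3=1$. The quenched free energy per site equals
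\begin{enumerate}
\item $F(\alpha)+F(1-\alpha)$ on the square lattice with laws $P_\alpha,P_{1-\alpha}$;
\item $\sum_iF(\alpha_i)$ on the triangular lattice with laws $P_{\alpha_1},P_{\alpha_2},P_{\alpha_3}$ in the three directions;
\item $\frac12\sum_iF(1-\alpha_i)$ on the hexagonal lattice with laws $P_{1-\alpha_1},P_{1-\alpha_2},P_{1-\alpha_3}$.
\end{enumerate}
In particular, for i.i.d.\ couplings of law $P_{1/2}$ on the square lattice and of law $P_{1/3}$ on the triangular lattice, the free energies are respectively
\[
\frac12+\frac{\ln2}2+\frac\pi4=1.6319\ldots\qquad\text{and}\qquad \frac34+\frac{\sqrt3\,\pi}8=1.4301\ldots
\]
\end{theo}

Theorem \ref{thmZon} extends this to any number of families of lines. As in Baxter's critical isoradial model, the geometry fixes the laws and there is no free temperature parameter. We make no claims about correlation functions.

The proofs do not use the results of \cite{Kor21}, but they borrow several ideas from elsewhere. Computing a free energy from an explicit stationary measure follows Sepp\"al\"ainen \cite{Sep12}; see \cite{CGS24} for single polymers on a cylinder. The chain of symmetric matrices is a matrix version of Smirnov's primitive of the square of a fermion \cite{Smi10}. Total positivity for the Ising model was developed in \cite{GP20}. Formally averaging several replicas over $P_\alpha$ gives weights of the type of the spinor $R$-matrix of \cite{SW78}, in an integral form close to that of \cite{CDI13}. We do not use replicas.

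\subsection{Layout of the paper}
Section \ref{secTM} recalls the transfer matrices and proves a star-triangle relation in law. Section \ref{secCell} constructs the state space of the Markov chain, and Section \ref{secLocal} proves the local relation behind stationarity. Section \ref{secInt} computes the total mass and proves Theorem \ref{thmCyl}. Section \ref{secLim} proves Theorem \ref{thmPlane}, with two computations deferred to Appendix \ref{app}.

\subsection{Notation}
The letter $c$ denotes positive constants that depend only on dimensions and may change from line to line. For $a\in\R_{>0}^n$ and $b\in\R_{>0}^m$ we write
\[
|a|=\prod_ia_i,\qquad \Delta(a)=\prod_{i<j}|a_i-a_j|,\qquad
\nu_n(da)=\frac{\Delta(a)\,da}{|a|^{(n+1)/2}},\qquad
\kk(a,b)=\prod_{i,l}\Big(\frac{\sqrt{a_ib_l}}{a_i+b_l}\Big)^{1/2}.
\]
The dual coupling $J^*$ is defined by $\sinh2J\sinh2J^*=1$. If $J\sim P_\alpha$ then $J^*\sim P_{1-\alpha}$, and $\ell(1-\alpha)=-\ell(\alpha)$. We write $Q_\alpha$ for the law of $t=2J$ when $J\sim P_\alpha$. It has density
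\begin{equation}\label{Q}
\frac{2(\sinh t)^{\alpha-1}}{\mathrm B(\frac\alpha2,\frac{1-\alpha}2)},\qquad t>0,
\end{equation}
where $\mathrm B$ is the Beta function. Finally, $\eta_x=(-1)^{x-1}$ and $\ve=(-1)^{N-1}$.

\section{Transfer matrices and star-triangle relation}\label{secTM}
In this section we reduce the Ising model to a product of random $2N\times2N$ matrices, following Kaufman \cite{Kau49}. We then explain what singles out the laws $P_\alpha$.

\subsection{Transfer matrices}
Consider $N\times2N$ matrices with columns $v_1,\dots,v_{2N}$, and put $v_{x+2N}=\ve v_x$. The \emph{boost} $B_x(t)$ is the $2N\times2N$ matrix which, acting on the right, replaces $(v_x,v_{x+1})$ by
\begin{equation}\label{boost}
(v_x\cosh t+v_{x+1}\sinh t,\ \ v_x\sinh t+v_{x+1}\cosh t).
\end{equation}
The sign $\ve$ ensures that $\wedge^NB_x(t)$ has nonnegative entries for $t\geq0$, including for $x=2N$.

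Let $M_T$ be a product of $T$ independent copies of $\prod_{x\text{ odd}}B_x(t_x)\prod_{x\text{ even}}B_x(t_x)$, where the $t_x$ are i.i.d.\ with law $Q_\alpha$. By the Furstenberg--Kesten theorem, the limit $\mathcal L_N=\lim T^{-1}\ln\|\wedge^NM_T\|$ exists almost surely and is deterministic.

\begin{lem}\label{lemTM}
We have $f_N(\alpha)=\frac12(\ln2-\ell(\alpha))+\frac1{2N}\mathcal L_N$.
\end{lem}

\begin{proof}
Let $\sx_i,\sz_i$ be the Pauli matrices. A row with horizontal couplings $J_i$ and vertical couplings $J_i'$ has transfer matrix
\[
\prod_i(2\sinh2J_i')^{1/2}\ \prod_ie^{J_i'^*\sx_i}\prod_ie^{J_i\sz_i\sz_{i+1}} .
\]
The scalar factor contributes $\frac12(\ln2-\ell(\alpha))$ to $f_N$. Let $A$ be the product of the remaining factors over $T$ rows. All the variables $2J_i$ and $2J_i'^*$ have law $Q_\alpha$.

The real matrices $\gamma_{2i-1}=\sx_1\cdots\sx_{i-1}\sz_i$ and $\gamma_{2i}=\gamma_{2i-1}\sx_i$ anticommute, and $\gamma_x^2=\eta_x$. Put $\gamma_{2N+1}=-\gamma_1$ and $\Pi=\prod_i\sx_i$. Then
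\[
\gamma_{2i-1}\gamma_{2i}=\sx_i,\qquad \gamma_{2i}\gamma_{2i+1}=\sz_i\sz_{i+1}\quad(i<N),\qquad \gamma_{2N}\gamma_{2N+1}=\sz_N\sz_1\Pi .
\]
Let $S$ be obtained from $A$ by replacing $\sz_N\sz_1$ with $\sz_N\sz_1\Pi$. In the eigenbasis of the $\sx_i$, the entries of $A$ dominate those of $S$ in absolute value. By Perron--Frobenius in the spin basis, the norm of $A$ is attained on $\{\Pi=1\}$, where $A=S$. Hence $\|A\|=\|S\|$.

Define signs by $s_1=1$ and $s_{x+1}=-\eta_xs_x$, so that $s_{2N+1}\gamma_{2N+1}=\ve\gamma_1$. Conjugation by $e^{t\gamma_x\gamma_{x+1}/2}$ acts on the elements $s_y\gamma_y$ by \eqref{boost}. Thus $S$ is the spin lift of $M_T$, up to transposition. If $e^{\pm r_1},\dots,e^{\pm r_N}$ with $r_i\geq0$ are the singular values of $M_T$, then $S^\top S$ has eigenvalues $e^{\pm r_1\pm\dots\pm r_N}$. Therefore $\|S\|^2=\|\wedge^NM_T\|$.
\end{proof}

\subsection{Star-triangle relation}
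Consider a star with couplings $L_1,L_2,L_3>0$. Summing over its central spin gives a constant $R$ times the weight of a triangle with couplings $K_1,K_2,K_3>0$, where $K_i$ is opposite to $L_i$. The map $L\mapsto K$ is a bijection of $(0,\infty)^3$ \cite[Section 6.4]{Bax82}.

\begin{prop}\label{propST}
Let $\alpha_1+\alpha_2+\alpha_3=1$. If the $K_i\sim P_{\alpha_i}$ are independent, then the $L_i$ are independent with laws $P_{1-\alpha_i}$. Moreover,
\begin{equation}\label{ER}
\E\ln R=\tfrac12\ln2-\tfrac12\sum_i\ell(\alpha_i)=\sum_i\big(F(1-\alpha_i)-F(\alpha_i)\big).
\end{equation}
\end{prop}

\begin{proof}
Put $\mathsf V(J)=(2\sinh2J)^{1/2}e^{J^*\sx_2}$. The star-triangle relation reads
\[
R\,e^{K_1\sz_1\sz_2}\,\mathsf V(K_2)\,e^{K_3\sz_1\sz_2}=\mathsf V(L_3)\,e^{L_2\sz_1\sz_2}\,\mathsf V(L_1).
\]
Acting by conjugation on three consecutive matrices $\gamma$ turns it into an identity in $SO(2,1)$:
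\[
g:=B_1(t_1)B_2(t_2)B_1(t_3)=B_2(t_1')B_1(t_2')B_2(t_3'),
\]
where $t=(2K_1,2K_2^*,2K_3)$ and $t'=(2L_3^*,2L_2,2L_1^*)$. We have
\[
g_{13}=\sinh t_1\sinh t_2=\sinh t_2'\sinh t_3',\qquad g_{31}=\sinh t_2\sinh t_3=\sinh t_1'\sinh t_2'.
\]
The pair $(t_1,t_2)$ gives polar coordinates for $ge_3$ on its invariant quadric, and $t_3$ parametrizes the stabilizer of $e_3$. So the Haar measure $dg$ is proportional to $\sinh t_2\,dt$. In the same way it is proportional to $\sinh t_2'\,dt'$.

The law of $t$ is $Q_{\alpha_1}\otimes Q_{\alpha_1+\alpha_3}\otimes Q_{\alpha_3}$, which is proportional to $g_{13}^{\alpha_1-1}g_{31}^{\alpha_3-1}dg$. In the coordinates $t'$ this measure is $Q_{\alpha_3}\otimes Q_{\alpha_1+\alpha_3}\otimes Q_{\alpha_1}$. This proves the first claim.

Taking determinants in the operator relation gives $R^2=2\sinh2L_1\sinh2L_3/\sinh2K_2$, and hence the first equality in \eqref{ER}. The second follows from $F(1-\alpha)-F(\alpha)=\frac12(1-2\alpha)\ln2-\frac12\ell(\alpha)$, which is read off from \eqref{F}.
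\end{proof}

\section{The state space}\label{secCell}
Here we enlarge the space on which the boosts act. We then construct the connected component that supports the stationary measure.

\subsection{Chains of symmetric matrices}
Let $\St$ be the set of pairs $(v,\Phi)$ of the following kind. The matrix $v=(v_1,\dots,v_{2N})$ has rank $N$, and $(\Phi_x)_{x\bmod 2N}$ are real symmetric $N\times N$ matrices with
\[
\Phi_x=\Phi_{x-1}-\eta_xv_xv_x^\top,\qquad D_x:=\det\Phi_x\neq0 .
\]
The boost $B_x(t)$ preserves $v_xv_x^\top-v_{x+1}v_{x+1}^\top$. We let it act on pairs by updating $\Phi_x$ according to this relation and keeping all other $\Phi_y$ fixed. Differentiating gives
\begin{equation}\label{Ddot}
\frac d{dt}\ln|D_x|=-2\eta_x\,v_x^\top\Phi_x^{-1}v_{x+1}.
\end{equation}

Equip $\St$ with the Leray measure
\[
dL=\delta\Big(\sum_{x=1}^{2N}\eta_xv_xv_x^\top\Big)\,dv\,d\Phi_y .
\]
It does not depend on the choice of $y$, so every boost preserves it. The group $GL_N(\R)$ acts freely and properly by $(v,\Phi)\mapsto(gv,g\Phi g^\top)$, and this action commutes with the boosts. It multiplies $dL$ by $|\det g|^{2N}$. Hence $\prod_x|D_x|^{-1/2}dL$ is invariant and descends to a measure $\m$ on $\St/GL_N$.

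Let $\eta=\diag(\eta_1,\dots,\eta_N)$, and split $v$ into
\[
V=(v_1,\dots,v_N),\qquad \widetilde V=(v_{2N},\dots,v_{N+1}).
\]
Then $V\eta V^\top=\Phi_0-\Phi_N=\widetilde V\eta\widetilde V^\top$. Where $V$ is invertible, coordinates on $\St/GL_N$ are given by
\[
X=\eta-V^\top\Phi_0^{-1}V,\qquad h=V^{-1}\widetilde V\in O(\eta):=\{h: h\eta h^\top=\eta\}.
\]
Put $\widetilde X=h^\top Xh$, $\Lambda=X\eta$ and $\widetilde\Lambda=\widetilde X\eta=h^\top\Lambda (h^\top)^{-1}$. A subscript $j$ on these matrices denotes the top left $j\times j$ corner. For $1\le j\leq N$ we have
\begin{equation}\label{Dcorner}
D_j/D_0=\det\Lambda_j,\qquad D_{2N-j}/D_0=\det\widetilde\Lambda_j .
\end{equation}

On the slice $V=1$ we have $\Phi_0^{-1}=(1-\Lambda)\eta$ and $d\Phi_0=|D_0|^{N+1}dX$. The Leray measure of $h$ is a Haar measure $dh$. Therefore
\begin{equation}\label{mchart}
\m=c\,|\det(1-\Lambda)|^{-1}\prod_{j=1}^N|\det\Lambda_j|^{-1/2}\prod_{j=1}^{N-1}|\det\widetilde\Lambda_j|^{-1/2}\,dX\,dh .
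\end{equation}

\subsection{Eigenvalues of corners}
Put $\theta_j=(-1)^{N+1-j}$, $\chi_j(z)=\det(z-\Lambda_j)$ and $\chi_0=1$. Suppose that, for every $j$, the eigenvalues of $\Lambda_j$ are
\[
\lambda^j_i=\theta_ja^j_i,\qquad 0<a^j_1<\dots<a^j_j .
\]
Consecutive corners then have no common eigenvalue. So each eigenvector $p^j_i$ of $\Lambda_j$ can be normalized to have last coordinate $1$. Let $P_j$ be the matrix with columns $p_i^j$, and let $n^j_i=(p_i^j)^\top\eta_j^{\circ}\,p_i^j$, where $\eta_j^\circ$ is the corner of $\eta$.

We call $X$ \emph{admissible} if, in addition, for every $j<N$ the first $j$ entries of the last column of $\Lambda_{j+1}$ form a vector
\[
\theta_{j+1}\sum_iw^j_ip^j_i\qquad\text{with all }w_i^j>0 .
\]
The next lemma is an indefinite analogue of the classical computation for interlacing eigenvalues, \emph{cf.} \cite{Ner03}.

\begin{lem}\label{lemGT}
For admissible $X$ we have
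\begin{equation}\label{nw}
\frac1{n_i^j}=\frac{\eta_j\chi_{j-1}(\lambda_i^j)}{\chi_j'(\lambda_i^j)},\qquad
(w_i^j)^2=\frac{\chi_{j-1}(\lambda_i^j)\chi_{j+1}(\lambda_i^j)}{\chi_j'(\lambda_i^j)^2},
\end{equation}
and all minors of $P_j$ are positive. The map $X\mapsto(a^1,\dots,a^N)$ is a diffeomorphism from the admissible matrices onto the set of all arrays of increasing positive sequences. In these coordinates
\begin{equation}\label{dX}
dX=c\prod_{j=1}^N\Delta(a^j)\,da^j\prod_{j=1}^{N-1}\prod_{i,l}(a^j_i+a_l^{j+1})^{-1/2}.
\end{equation}
\end{lem}

\begin{proof}
We drop the superscript $j$ where possible. The eigenvectors are orthogonal for the form $\eta_j^\circ$, so
\[
(z-\Lambda_j)^{-1}=\sum_i\frac{p_ip_i^\top\eta_j^\circ}{n_i(z-\lambda_i)} .
\]
The bottom right entry of this matrix is $\chi_{j-1}/\chi_j$. The Schur complement formula gives
\[
\frac{\chi_{j+1}(z)}{\chi_j(z)}=z-\Lambda_{j+1,j+1}-\eta_{j+1}\sum_i\frac{w_i^2n_i}{z-\lambda_i}.
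\]
Taking residues in these two identities yields \eqref{nw}.

Conversely, let $X_j$ and any $a^{j+1}$ be given. The proposed value of $w_i^2$ is positive, because the degrees of $\chi_{j\pm1}$ differ by two and all their roots lie on the other side of $0$ from $\lambda_i$. The $w_i$ and the trace then determine a unique admissible extension $X_{j+1}$ with the prescribed spectrum.

For the Jacobian, put $\omega_i=w_i^2|n_i|=|\chi_{j+1}(\lambda_i)/\chi_j'(\lambda_i)|$. Since $|\det P_j|=\prod_i|n_i|^{1/2}$, the Lebesgue measure of the new off-diagonal column is $\prod_id\omega_i/(2\sqrt{\omega_i})$. The Lebesgue measure of the coefficients of $\chi_{j+1}$ has two expressions:
\[
\Delta(a^j)\,d\omega\,dX_{j+1,j+1}=\Delta(a^{j+1})\,da^{j+1}.
\]
Also $\prod_i\omega_i=\Delta(a^j)^{-2}\prod_{i,l}(a_i^j+a_l^{j+1})$. Multiplying over $j$ gives \eqref{dX}.

Finally, the eigenvalue equation gives
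\[
p_l^{j+1}=\Big(\sum_i\frac{w_i\,p_i^j}{a_i^j+a_l^{j+1}},\ 1\Big).
\]
Thus $P_{j+1}=\diag(P_j\diag(w),1)\,C$, where $C$ is the Cauchy matrix $[1/(a_i^j+a_l^{j+1})]$ with a last row of ones appended. All minors of $C$ are positive by Cauchy's determinant formula. The claim about $P_j$ follows by induction and the Cauchy--Binet formula.
\end{proof}

\subsection{The positive cell}
Let $X$ and $\widetilde X$ be admissible, with arrays $(a^j)$ and $(b^j)$ such that $a^N=b^N=:a$. Write $P=P_N$ and $n_i=n_i^N$, and use tildes for the corresponding data of $\widetilde X$. By \eqref{nw}, $n_i$ and $\widetilde n_i$ have the same sign.

The matrices $h\in O(\eta)$ with $\widetilde X=h^\top Xh$ are those for which $h^\top p_i=\pm(n_i/\widetilde n_i)^{1/2}\,\widetilde p_i$. Since $P^{-1}=\diag(n)^{-1}P^\top\eta$, one choice of these signs gives
\begin{equation}\label{hdef}
\eta_N\,\eta h=PW\widetilde P^\top,\qquad W=\diag(W_i),\quad W_i=|n_i\widetilde n_i|^{-1/2}.
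\end{equation}
The \emph{positive cell} $\C\subset\St/GL_N$ is the set of all points $(X,h)$ obtained in this way. It is parametrized by $a$ and by the sequences $a^j,b^j$ with $j<N$.

\begin{prop}\label{propCell}
The cell $\C$ has the following properties.
\begin{enumerate}
\item On $\C$, all $N\times N$ minors of $v$ are nonzero and have the same sign.
\item On $\C$, the derivative \eqref{Ddot} is positive for every $x$.
\item $\C$ is open and closed in $\St/GL_N$.
\item On $\C$,
\[
\m=c\,\kk(a,1)^2\,\nu_N(da)\prod_{j=1}^{N-1}\kk(a^j,a^{j+1})\,\kk(b^j,b^{j+1})\,\nu_j(da^j)\,\nu_j(db^j).
\]
\end{enumerate}
\end{prop}

\begin{proof}
We work on the slice $V=1$.

(1) By Laplace expansion, the $N\times N$ minors of $v$ are the minors of all sizes of the matrix $[(-1)^{N-i}h_{il}]=\eta_N\eta h$. They are positive by \eqref{hdef} and Lemma \ref{lemGT}.

(2) For $x=j<N$, the boost fixes $D_0$ and replaces $X$ by $B_j^\top XB_j$. By \eqref{Dcorner}, the derivative equals
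\[
\frac d{dt}\ln|\det X_j|=2\eta_j\eta_{j+1}\theta_{j+1}\sum_i\frac{w^j_i}{\lambda^j_i}=2\sum_i\frac{w_i^j}{a_i^j}>0 .
\]
The case $x=2N-j$ is the same with $\widetilde X$ in place of $X$.

For the two remaining values of $x$ we use
\[
\Phi_0^{-1}=(1-\Lambda)\eta,\qquad \Phi_N^{-1}=(\Lambda^{-1}-1)\eta,\qquad \Lambda P=-P\diag(a).
\]
By \eqref{Ddot} and \eqref{hdef}, the derivatives for $x=2N$ and $x=N$ are respectively
\[
2\sum_i(1+a_i)W_iP_{1i}\widetilde P_{1i}\qquad\text{and}\qquad 2\sum_i(1+a_i^{-1})W_i .
\]
Both are positive.

(3) Openness is clear. Suppose that points of $\C$ converge in $\St/GL_N$. The matrix $\Phi_N\Phi_0^{-1}$ has the same spectrum as $\Lambda$, which is negative. So $V\eta V^\top=\Phi_0-\Phi_N$ is invertible in the limit, and $X,\widetilde X,h$ converge.

All the numbers $a_i^j,b_i^j$ then converge, and the limits are nonzero because $D_x\neq0$. In particular, the values $\chi_{j\pm1}(\lambda_i^j)$ stay away from zero. If two entries of $a^j$ with $j<N$ merged, then $|X_{j,j+1}|=\sum_iw_i^j$ would diverge by \eqref{nw}. The same applies to $b^j$. If two entries of $a$ merged, then $|h_{NN}|=\sum_iW_i$ would diverge. So the limiting arrays consist of strictly increasing positive sequences, and the limit point lies in $\C$.

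(4) Weyl's Jacobian formula gives $d\widetilde X=c\,\Delta(a)\,da\,dh$. Comparing with \eqref{dX} for $\widetilde X$, we find that for fixed $X$
\[
dh=c\prod_{j<N}\Delta(b^j)\prod_{i,l}(b_i^j+b_l^{j+1})^{-1/2}\,db^j .
\]
Substitute this and \eqref{dX} into \eqref{mchart}. It remains to check the powers of $|a^j|$. For $j<N$, the two kernels containing $a^j$ supply $|a^j|^{j/2}$ and $\nu_j$ supplies $|a^j|^{-(j+1)/2}$, which gives $|a^j|^{-1/2}$. The same holds for $b^j$. At the top level the two kernels and $\nu_N$ supply $|a|^{-1}$, while $\kk(a,1)^2=|a|^{1/2}\prod_i(1+a_i)^{-1}$. This agrees with \eqref{mchart}.
\end{proof}

\section{Local relation}\label{secLocal}
We now attach a real parameter $u_x$ to each column $v_x$, and show that a random boost exchanges two neighboring parameters. For $u=(u_x)_{x\bmod 2N}$ define the measure
\[
\m_u=\mathbf 1_{\C}\prod_{x=1}^{2N}|D_x/D_{x-1}|^{u_x}\ \m .
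\]

\begin{prop}\label{propLocal}
Suppose that $u_{x+1}-u_x=\alpha/2$ with $\alpha\in(0,1)$. Then the boost $B_x(t)$, with an independent $t\sim Q_\alpha$, maps $\m_u$ to $\m_{u'}$. Here $u'$ is $u$ with $u_x$ and $u_{x+1}$ exchanged.
\end{prop}

\begin{proof}
Fix an orbit of $B_x(\cdot)$ through a point of $\C$. Define $r_{ij}=\eta_xv_{x+i}^\top\Phi_{x-1}^{-1}v_{x+j}$ for $i,j\in\{0,1\}$ at that point. Along the orbit,
\[
\frac{D_x(t)}{D_{x-1}}=1-\frac{r_{00}-r_{11}}2-\frac{r_{00}+r_{11}}2\cosh2t-r_{01}\sinh2t,
\qquad
\frac{D_{x+1}}{D_{x-1}}=(1-r_{00})(1+r_{11})+r_{01}^2 .
\]
It follows that
\begin{equation}\label{disc}
D_x(t)=A_1e^{2t}+A_0+A_{-1}e^{-2t},\qquad A_0^2-4A_1A_{-1}=D_{x-1}D_{x+1}.
\end{equation}

Let $\mathcal T$ be the set of times at which the orbit lies in $\C$. By Proposition \ref{propCell}(3), it is a union of components of $\{t: D_x(t)\neq0\}$. By Proposition \ref{propCell}(2), $|D_x|$ increases on each of these components. So $\mathcal T$ is either $\R$ or a half-line $(t_0,\infty)$ with $D_x(t_0)=0$.

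Suppose that $\mathcal T=\R$. Then all minors of $v$ keep their sign for all $t$. For any $N-1$ columns other than $v_x$ and $v_{x+1}$, this forces the two minors obtained by adjoining $v_x$ and $v_{x+1}$ to be equal. Since $N\geq2$ and the columns are in general position, we get $v_x=v_{x+1}$. This contradicts Proposition \ref{propCell}(1).

Shift time so that $t_0=0$. By \eqref{disc},
\[
|D_x(t)|=\sinh^2t\,(p\coth t+q),\qquad p=2|D_{x-1}D_{x+1}|^{1/2},
\]
for some real $q$. Lift $\m_u$ to $\St$. Its density with respect to the boost-invariant measure $dL$ is $\mathbf 1_{t>0}|D_x(t)|^{-(1+\alpha)/2}$ times a factor that is constant along the orbit. The random boost convolves this density with \eqref{Q}.

Put $Y=\coth t$ and $Y'=\coth s$. Then $\sinh(t-s)=(Y'-Y)\sinh t\sinh s$ and $|ds|=\sinh^2s\,dY'$. All powers of $\sinh s$ cancel, and
\begin{align*}
\int_0^t\sinh^{\alpha-1}(t-s)\,|D_x(s)|^{-\frac{1+\alpha}2}ds
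&=\sinh^{\alpha-1}t\int_Y^\infty(Y'-Y)^{\alpha-1}(pY'+q)^{-\frac{1+\alpha}2}dY'\\
&=\mathrm B\big(\alpha,\tfrac{1-\alpha}2\big)\,p^{-\alpha}\,|D_x(t)|^{-\frac{1-\alpha}2}.
\end{align*}
The duplication formula gives $2^{-\alpha}\mathrm B(\alpha,\frac{1-\alpha}2)=\frac12\mathrm B(\frac\alpha2,\frac{1-\alpha}2)$, which cancels the normalization in \eqref{Q}. The net effect is to multiply the density by $|D_x|^{\alpha}|D_{x-1}D_{x+1}|^{-\alpha/2}$. This is exactly the exchange of $u_x$ and $u_{x+1}$.
\end{proof}

\section{Integral expression for the total mass}\label{secInt}
In this section we compute $\m_u(\C)$ and deduce Theorem \ref{thmCyl}. Write $K_\gamma(z)=\Gamma(\gamma+z)\Gamma(\gamma-z)$.

\begin{theo}\label{thmMass}
If $|u_x|<\frac14$ for all $x$, then $\m_u(\C)$ is finite and
\[
\m_u(\C)=c\int_{\R^N}\prod_{i<j}(y_i-y_j)\sinh\big(2\pi(y_i-y_j)\big)\prod_{j=1}^N\prod_{x=1}^{2N}K_{1/4}(u_x-\ii y_j)\,dy .
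\]
\end{theo}

Define functions on $\R_{>0}^n$ by $G_{z_1}(a)=a^{z_1}$ and
\begin{equation}\label{Gdef}
G_{z_1,\dots,z_n}(a)=\int\kk(a,b)\,\big(|a|/|b|\big)^{z_n}\,G_{z_1,\dots,z_{n-1}}(b)\,\nu_{n-1}(db).
\end{equation}
By \eqref{Dcorner} and Proposition \ref{propCell}(4),
\begin{equation}\label{massG}
\m_u(\C)=c\int G_{u_1,\dots,u_N}(a)\,G_{-u_{2N},\dots,-u_{N+1}}(a)\,\kk(a,1)^2\,\nu_N(da).
\end{equation}

\begin{rem}
The recursion \eqref{Gdef} is that of Halln\"as and Ruijsenaars \cite{HR15} for the hyperbolic Calogero--Moser system, at coupling $\frac12$. Lemmas \ref{lemQ} and \ref{lemStade} below are instances of Baxter operator identities of the kind studied in \cite{BDKK24}. The second is an analogue of Stade's formula \cite{Sta02}. We include short proofs for this value of the coupling.
\end{rem}

\subsection{Spherical functions}
We use classical facts about the cone of real positive definite $n\times n$ matrices; see \cite[Chapters VII and XIV]{FK94} and \cite[Section 4.6]{GV88}. The invariant measure on the cone is $d^*A=(\det A)^{-(n+1)/2}dA$, and its radial part is $c\,\nu_n$. The spherical functions are
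\[
\varphi_z(A)=\int_{O(n)}\prod_{j=1}^n\Big(\frac{\det(k^\top Ak)_j}{\det(k^\top Ak)_{j-1}}\Big)^{z_j+(2j-n-1)/4}dk .
\]
They depend only on the spectrum of $A$ and are symmetric in $z$. They satisfy $\varphi_z(A^{-1})=\varphi_{-z}(A)$ and $\varphi_{z+w}=\det^w\varphi_z$ for scalar $w$. We also need the following three facts.
\begin{enumerate}
\item[(S1)] If $\operatorname{Re}z_j>\frac{n-1}4$ for all $j$, then
\[
\int e^{-\tr CB}\varphi_z(B)\,d^*B=c\prod_j\Gamma\big(z_j-\tfrac{n-1}4\big)\,\varphi_{-z}(C).
\]
\item[(S2)] For real $z$ and $a_i=e^{H_i}$ we have $\varphi_z(a)\leq\exp(\max_j|z_j|\sum_i|H_i|)\,\varphi_0(a)$. The density of $\varphi_0^2\,\nu_n$ in the variables $H$ is bounded by a polynomial.
\item[(S3)] For symmetric $f,g\in L^2(\nu_n)$, with $\widehat f(y)=\int f\varphi_{-\ii y}\,d\nu_n$, the Plancherel formula reads
\[
\int fg\,d\nu_n=c\int_{\R^n}\widehat f(y)\,\widehat g(-y)\prod_{i<j}(y_i-y_j)\tanh\big(\pi(y_i-y_j)\big)\,dy .
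\]
\end{enumerate}

\begin{lem}\label{lemQ}
Let $m\in\{n,n+1\}$, $\gamma=(m-n+1)/4$ and $a\in\R^m_{>0}$. Suppose that $|\operatorname{Re}(z_j-w)|<\gamma$ for all $j$. Then
\[
\int\kk(a,b)\big(|a|/|b|\big)^{w}\varphi_z(b)\,\nu_n(db)=c\prod_{j=1}^nK_\gamma(z_j-w)\times
\begin{cases}\varphi_z(a),&m=n,\\ \varphi_{(z,w)}(a),&m=n+1.\end{cases}
\]
Consequently $G_z=c\prod_{i<j}K_{1/2}(z_i-z_j)\,\varphi_z$ whenever $|\operatorname{Re}(z_i-z_j)|<\frac12$ for all $i,j$.
\end{lem}

\begin{proof}
Shifting $z$, we may assume $w=0$. Let $A=\diag(a)$, let $B$ have spectrum $b$, and put $C_k=(k^\top A^{-1}k)_n$ for $k\in O(m)$. We use the classical identity
\begin{equation}\label{cauchy}
\prod_{i,l}(1+b_l/a_i)^{-1/2}=\int_{O(m)}\det(1+C_kB)^{-m/2}\,dk .
\end{equation}
To verify it, pad $B$ with zeros to size $m$. The left side is $\E\exp(-\frac12\tr A^{-1}\Xi B\Xi^\top)$, where $\Xi$ is a standard Gaussian $m\times m$ matrix. Write $\Xi=kS^{1/2}$, with $k$ Haar distributed and $S$ an independent Wishart matrix. After averaging over $k$, the matrix $S^{1/2}BS^{1/2}$ may be replaced by the isospectral matrix $B^{1/2}SB^{1/2}$. The Laplace transform of $S$ then gives the right side.

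Next write $\det(C^{-1}+B)^{-m/2}=c\int e^{-\tr S(C^{-1}+B)}(\det S)^{m/2}d^*S$. Applying (S1) first in $B$ and then in $S$ gives
\[
\int\det(1+CB)^{-m/2}(\det B)^{m/4}\varphi_z(B)\,d^*B=c\prod_jK_\gamma(z_j)\,\varphi_{-z-m/4}(C).
\]
We have $\kk(a,b)=|a|^{-n/4}|b|^{m/4}\prod_{i,l}(1+b_l/a_i)^{-1/2}$. By \eqref{cauchy}, the integral in the lemma therefore equals
\[
c\prod_jK_\gamma(z_j)\ |a|^{-n/4}\int_{O(m)}\varphi_{-z-m/4}(C_k)\,dk .
\]
For $m=n$, the factors after the product over $j$ combine to $\varphi_z(a)$. For $m=n+1$, insert the definition of $\varphi$ and use $|a|^{-1}=\det A^{-1}$. The resulting exponents are those defining $\varphi_{(-z,0)}(A^{-1})=\varphi_{(z,0)}(a)$. The last claim follows from \eqref{Gdef} by induction.
\end{proof}

\begin{lem}\label{lemStade}
Let $u\in(-\frac14,\frac14)^n$ and $z\in\ii\R^n$. Then
\[
\int G_u(a)\,G_{-z}(a)\,\kk(a,1)\,\nu_n(da)=c\prod_{i,j=1}^nK_{1/4}(u_i-z_j).
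\]
\end{lem}

\begin{proof}
For $n=1$ this is a Beta integral. For $n>1$, let $u',z'$ denote $u,z$ without their last entries. Expand $G_u(a)$ by \eqref{Gdef} and use $\kk(a,b)\kk(a,1)=\kk(a,(b,1))$. Integrating over $a$ by Lemma \ref{lemQ} gives
\[
c\prod_{j\leq n}K_{1/4}(u_n-z_j)\int G_{u'}(b)\,G_{-z}(b,1)\,\nu_{n-1}(db).
\]
Now expand $G_{-z}(b,1)$ by \eqref{Gdef}, with integration variable $d$. Integrate over $b$, again by Lemma \ref{lemQ}. The last integral becomes
\[
c\prod_{i<n}K_{1/4}(u_i-z_n)\int G_{u'}(d)\,G_{-z'}(d)\,\kk(d,1)\,\nu_{n-1}(dd),
\]
and we conclude by induction. For $z=0$ all integrands are positive, and that case dominates the general one. This justifies changing the order of integration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmMass}]
Set $f=G_{u_1,\dots,u_N}\kk(\cdot,1)$ and $g=G_{-u_{2N},\dots,-u_{N+1}}\kk(\cdot,1)$. We have $\kk(a,1)\leq\exp(-\frac14\sum_i|H_i|)$. By Lemma \ref{lemQ} and (S2), both functions belong to $L^2(\nu_N)$ and to $L^1(\varphi_0\nu_N)$. In particular, \eqref{massG} is finite.

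Since $K_{1/2}(\ii y)=\pi/\cosh\pi y$, Lemmas \ref{lemQ} and \ref{lemStade} give
\[
\widehat f(y)=c\prod_{i<j}\cosh\big(\pi(y_i-y_j)\big)\prod_{j}\prod_{x\leq N}K_{1/4}(u_x-\ii y_j).
\]
The same formula holds for $\widehat g(-y)$, with $x>N$ in place of $x\leq N$. Apply (S3) to \eqref{massG}.
\end{proof}

\subsection{Proof of Theorem \ref{thmCyl}}
Let
\[
\Sigma=\sum_{x\text{ odd}}\ln|D_x|-\sum_{x\text{ even}}\ln|D_x| ,
\]
which is a function on $\St/GL_N$. For $u_x=\pm\eta_x\alpha/4$ we have $\m_u=e^{\pm\alpha\Sigma/2}\mathbf 1_\C\,\m$. Theorem \ref{thmMass} gives
\begin{equation}\label{laplace}
\int_\C e^{\pm\alpha\Sigma/2}\,d\m=c\,\I_N(\alpha),\qquad |\alpha|<1 .
\end{equation}
Let $\pi_\pm$ be the corresponding probability measures. Under them $\Sigma$ is integrable, with mean $\pm2(\ln\I_N)'(\alpha)$.

By Proposition \ref{propLocal}, the layer of odd boosts maps $\pi_-$ to $\pi_+$, and the layer of even boosts maps $\pi_+$ back to $\pi_-$. Start from a state of law $\pi_-$, independent of the boosts, and choose a representative in $\St$. The states after $T=0,1,2,\dots$ double layers form a stationary sequence in $\St/GL_N$.

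In each double layer, the quantity $\sum_{x\text{ odd}}\ln|D_x|$ changes only during the odd layer. Its increment equals the increment of $\Sigma$ during that layer. These increments are therefore stationary and integrable, with mean $4(\ln\I_N)'(\alpha)$.

Let $[v]$ denote the vector of $N\times N$ minors of $v$. It evolves by the nonnegative matrix $\wedge^NM_T$. Its initial entries are nonzero and of the same sign, so $T^{-1}\ln\|[v(T)]\|\to\mathcal L_N$. The quantity $\ln|D_x|-2\ln\|[v]\|$ is $GL_N$-invariant, so its law does not depend on $T$. Hence
\[
\frac1T\sum_{x\text{ odd}}\ln|D_x(T)|\longrightarrow2N\mathcal L_N\qquad\text{in probability}.
\]
By Birkhoff's theorem, this limit has the same mean as one increment. Thus $\mathcal L_N=\frac2N(\ln\I_N)'(\alpha)$, and Lemma \ref{lemTM} finishes the proof. \qed

\begin{rem}
The formula is easy to test at $N=1$. Barnes' first lemma gives $\I_1(\alpha)=c/\cos\frac{\pi\alpha}2$, and the mean of $P_\alpha$ is $\frac\pi4\tan\frac{\pi\alpha}2$. The right side of Theorem \ref{thmCyl} becomes $\E J+\E\ln(2\cosh J')$, with $J\sim P_\alpha$ and $J'\sim P_{1-\alpha}$. This is the free energy of a chain with a loop at every site.
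\end{rem}

\section{Limit theorem}\label{secLim}
It remains to let $N\to\infty$ and to pass to other lattices. Deleting a set of edges changes $\ln Z$ by at most the sum of their couplings, and these have finite means. The usual subadditivity argument shows that the quenched free energy exists along any sequence of regions with negligible boundary. For the square lattice it equals $\lim_Nf_N(\alpha)$.

\subsection{Square lattice}
Put $c_\pm=(1\pm\alpha)/4$ and
\[
\kappa(y)=\tfrac12\ln|y\sinh2\pi y|,\qquad U_\alpha(y)=-\ln|\Gamma(c_++\ii y)\Gamma(c_-+\ii y)|^2 .
\]
The integrand of $\I_N(\alpha)$ is $\exp\big(\sum_{i\neq j}\kappa(y_i-y_j)-N\sum_jU_\alpha(y_j)\big)$. Let $\rho_\alpha$ be the probability density
\[
\rho_\alpha(y)=\frac{4\cos\frac{\pi\alpha}2\,\cosh2\pi y}{\cosh4\pi y+\cos\pi\alpha},
\qquad\text{with Fourier transform}\quad
\widehat\rho_\alpha(t)=\frac{\cosh(\alpha t/4)}{\cosh(t/4)} .
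\]
Define $\mathcal E_\beta(\rho)=\int(\kappa*\rho)\rho-\int U_\beta\rho$. The following lemma is proved in Appendix \ref{app}.

\begin{lem}\label{lemComp}
The function $2\kappa*\rho_\alpha-U_\alpha$ is constant on $\R$. Moreover,
\[
\partial_\beta\mathcal E_\beta(\rho_\alpha)\big|_{\beta=\alpha}=\frac12+\alpha\ell(\alpha)+\frac\pi4\tan\frac{\pi\alpha}2+\frac{\pi\alpha}2\cot\pi\alpha=:g(\alpha).
\]
\end{lem}

\begin{prop}\label{propLim}
For $\alpha\in(0,1)$ we have $N^{-2}(\ln\I_N)'(\alpha)\to g(\alpha)$ as $N\to\infty$.
\end{prop}

\begin{proof}
Jensen's inequality with respect to $\rho_\alpha^{\otimes N}$ gives
\begin{equation}\label{lower}
\liminf_{N\to\infty} N^{-2}\ln\I_N(\beta)\geq\mathcal E_\beta(\rho_\alpha)\qquad\text{for all }\beta\in(0,1).
\end{equation}

For the upper bound, write $\rho=\rho_\alpha$ and set
\[
\kappa_\delta(y)=\pi|y|+\tfrac14\ln(y^2+\delta^2)+\tfrac12\ln\big(1-e^{-\delta-4\pi|y|}\big)-\tfrac12\ln2 .
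\]
Then $\kappa_\delta\geq\kappa$, and $\kappa_\delta-\kappa\to0$ in $L^1$ as $\delta\to0$. Since $\rho$ is bounded, $(\kappa_\delta-\kappa)*\rho\to0$ uniformly.

Let $\xi=\sum_j\delta_{y_j}-N\rho$, a signed measure of total mass zero. The second and third terms of $\kappa_\delta$ are conditionally negative definite kernels. Therefore
\[
\iint\kappa_\delta(y-y')\,d\xi\,d\xi\leq\pi\iint|y-y'|\,d\xi\,d\xi=-2\pi\int_\R\xi\big((-\infty,y]\big)^2dy .
\]
Choose $R_N=O(\ln N)$ such that $\rho$ has mass at most $1/(2N)$ outside $[-R_N,R_N]$. The last integral is then at least $\frac14(\max_j|y_j|-R_N)_+$.

Now bound $\sum_{i\neq j}\kappa(y_i-y_j)$ by $\sum_{i,j}\kappa_\delta(y_i-y_j)-N\kappa_\delta(0)$, and expand around $N\rho$. By Lemma \ref{lemComp}, the logarithm of the integrand of $\I_N(\alpha)$ is at most
\[
N^2\big(\mathcal E_\alpha(\rho)+o_\delta(1)\big)-N\kappa_\delta(0)-\tfrac\pi2\big(\max_j|y_j|-R_N\big)_+ ,
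\]
where $o_\delta(1)\to0$ as $\delta\to0$, uniformly in $N$. The exponential of the last term has integral $e^{O(N\ln N)}$. Together with \eqref{lower}, this gives
\[
N^{-2}\ln\I_N(\alpha)\longrightarrow\mathcal E(\alpha):=\mathcal E_\alpha(\rho_\alpha).
\]

By \eqref{laplace}, the functions $\ln\I_N$ are convex, and so is $\mathcal E$. By \eqref{lower}, $g(\alpha)$ is a subgradient of $\mathcal E$ at $\alpha$. Since $g$ is continuous, $\mathcal E$ is differentiable with $\mathcal E'=g$. Convexity then gives convergence of the derivatives.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmPlane}(1)]
By Theorem \ref{thmCyl} and Proposition \ref{propLim}, the free energy is $\frac12(\ln2-\ell(\alpha))+g(\alpha)$. This expression and $F(\alpha)+F(1-\alpha)$ both simplify to
\[
\frac{1+\ln2}2+\frac\pi{4\sin\pi\alpha}+\Big(\alpha-\frac12\Big)\Big(\ell(\alpha)+\frac\pi2\cot\pi\alpha\Big).\qedhere
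\]
\end{proof}

\subsection{Three or more families of lines}
Take a tiling of a simply connected region by unit rhombi, and color its vertices black and white alternately. Place spins at the black vertices, and let each rhombus contribute the edge $e$ joining its two black vertices. If the angle of the rhombus at these vertices is $\pi\alpha_e$, give $e$ an independent coupling of law $P_{\alpha_e}$. The lines that carry the parameters are the chains of rhombi glued along parallel sides.

A \emph{flip} retiles a hexagon made of three rhombi, and so exchanges a star and a triangle. By Proposition \ref{propST}, the quantity
\begin{equation}\label{defect}
\mathcal D=\E\ln Z-\sum_eF(\alpha_e)
\end{equation}
is invariant under flips.

A region tiled by translates of a single rhombus carries the square lattice model with laws $P_\alpha,P_{1-\alpha}$. Suppose that a tiling of diameter $O(n)$ consists of a bounded number of such regions, with fixed rhombus shapes and total boundary length $O(n)$. Then $\mathcal D=o(n^2)$ by Theorem \ref{thmPlane}(1).

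\begin{proof}[Proof of Theorem \ref{thmPlane}(2) and (3)]
Stack unit cubes in the corner of an octant, at the positions $(i,j,k)\in\mathbb Z_{\geq0}^3$ with $i+j+k<n$. Project the visible surface to the plane so that the coordinate vectors become unit vectors making angles $\pi(1-\alpha_i)$.

For one coloring, the resulting tiling carries a triangular piece of the triangular lattice in (2). For the other coloring, it carries a piece of the hexagonal lattice in (3). Removing the cubes one at a time is a sequence of flips. It ends with three regions, each tiled by translates of one rhombus. Hence $\mathcal D=o(n^2)$ for the original tiling.

The triangular lattice has one edge of each direction per site, and the hexagonal lattice has one per two sites. This gives the formulas. The two numerical values follow from $\ell(\frac12)=0$ and $\ell(\frac13)=-\ln2-\frac\pi{2\sqrt3}$.
\end{proof}

\begin{theo}\label{thmZon}
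Fix pairwise non-parallel unit vectors $e_1,\dots,e_m$ in the plane. Consider the polygon $\sum_i[0,n_ie_i]$ with positive integers $n_i$, and put $n=\sum_in_i$. Uniformly over its tilings by unit rhombi,
\[
\E\ln Z=\sum_eF(\alpha_e)+o(n^2)\qquad\text{as }n\to\infty .
\]
\end{theo}

\begin{proof}
Any two such tilings are connected by flips \cite{Ken93}. One of them consists of $\binom m2$ parallelograms, each tiled by translates of one rhombus. The claim follows from the invariance of \eqref{defect}.
\end{proof}

\appendix
\section{Appendix: Computations for Lemma \ref{lemComp}}\label{app}

\subsection{The equilibrium condition}
The product formula for $\sinh$ gives
\[
\kappa(y)=\mathrm{const}+\ln|y|+\frac12\sum_{n\geq1}\ln\big(1+4y^2/n^2\big).
\]
For $r\geq0$ and $\rho=\rho_\alpha$ we have
\[
\frac12\int\ln\frac{(y-y')^2+r^2}{y'^2+r^2}\,\rho(y')\,dy'=\int_0^\infty e^{-rt}\,\widehat\rho(t)\,\frac{1-\cos ty}t\,dt .
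\]
Summing over $r=n/2$ with $n\geq0$ gives
\[
\kappa*\rho(y)-\kappa*\rho(0)=\int_0^\infty\frac{\widehat\rho(t)}{1-e^{-t/2}}\,\frac{1-\cos ty}t\,dt .
\]
In the same way, the product formula for $\Gamma$ gives
\[
U_\alpha(y)-U_\alpha(0)=2\int_0^\infty\frac{e^{-c_+t}+e^{-c_-t}}{1-e^{-t}}\,\frac{1-\cos ty}t\,dt .
\]
The first claim of the lemma follows, because $\widehat\rho_\alpha(t)=(e^{-c_+t}+e^{-c_-t})/(1+e^{-t/2})$.

\subsection{The derivative}
We have
\[
-\partial_\alpha U_\alpha(y)=\frac12\operatorname{Re}\big[\Psi(c_++\ii y)-\Psi(c_-+\ii y)\big]=\frac12\int_0^\infty\frac{e^{-c_-t}-e^{-c_+t}}{1-e^{-t}}\cos ty\,dt .
\]
Integrating against $\rho_\alpha$ and substituting $t=4q$ gives
\[
\partial_\beta\mathcal E_\beta(\rho_\alpha)\big|_{\beta=\alpha}=\int_0^\infty\frac{\sinh2\alpha q}{\sinh2q}\,dq+\frac12\int_0^\infty\frac{\sinh2\alpha q}{\cosh^2q}\,dq .
\]
The first integral equals $\frac\pi4\tan\frac{\pi\alpha}2$. After integration by parts, the second term equals $\frac\alpha2\big(b(1-\alpha)+b(1+\alpha)\big)$, where
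\[
b(z)=\int_0^\infty\frac{e^{-zs}}{1+e^{-s}}\,ds=\tfrac12\Psi\big(\tfrac{z+1}2\big)-\tfrac12\Psi\big(\tfrac z2\big).
\]
We have $b(1+\alpha)=\frac1\alpha-b(\alpha)$. The reflection formula for $\Psi$ gives $b(1-\alpha)-b(\alpha)=2\ell(\alpha)+\pi\cot\pi\alpha$. Adding the terms yields $g(\alpha)$. \qed

\end{document}
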